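\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Char}{\mathrm{Char}}
\newcommand{\SW}{\mathrm{SW}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{The Poincar\'e sphere, definite lattices and $SO(3)$ monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth negative definite 4-manifold bounded by the Poincar\'e sphere has intersection form $\langle -1\rangle^r$ or $-E_8\oplus\langle -1\rangle^r$, with no assumption on its homology or fundamental group. This answers a question of Choe and Park. The conclusion was previously known when the homology has no 2-torsion.
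\end{abstract}

\section{Introduction}\label{sec:intro}

For a smooth, compact, oriented 4-manifold $X$, write $L_X$ for $H_2(X;\Z)/\mathrm{Tor}$ with its intersection pairing. Donaldson's theorem states that $L_X$ is diagonal whenever $X$ is closed and definite. It was proved first for simply connected manifolds \cite{d83}, and later for arbitrary fundamental groups \cite{d87}. In this article we take the second step for manifolds bounded by the Poincar\'e sphere.

Call a positive definite integral lattice \emph{reduced} if it has no vector of norm 1. For a rational homology 3-sphere $Y$, let $\mathscr{I}(Y)$ be the set of isomorphism classes of reduced lattices $L$ such that $Y$ bounds some $X$ as above with $L_X\cong -(L\oplus\langle 1\rangle^r)$ for some $r\geqslant 0$. No condition is placed on $H_1(X;\Z)$.

Let $P=\Sigma(2,3,5)$, oriented as the boundary of the negative definite $E_8$ plumbing. It is $-1$ surgery on the left-handed trefoil, so $\mathscr{I}(P)$ contains $E_8$ and the zero lattice. The correction term inequality \cite{os} and the work of Elkies \cite{elkies1,elkies2} leave thirteen further candidates, of ranks 12 through 23. Choe and Park \cite[\S 1]{cp} record the resulting bounds $2\leqslant|\mathscr{I}(P)|\leqslant 15$ and ask for the exact value.

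\begin{theorem}\label{thm:poincare}
$\mathscr{I}(P)=\{0,E_8\}$.
\end{theorem}

Fr\o yshov excluded the thirteen lattices for simply connected fillings in his thesis \cite{fr-thesis}, and Scaduto excluded them for fillings without 2-torsion in their homology \cite[Cor.~1.4]{sc-forms}. Those proofs use instantons with coefficients modulo a power of 2. Each reducible instanton is repeated once for every torsion class, so enough 2-torsion makes the count vanish. Such a hypothesis can be essential: Donaldson's mod 2 theorem on even forms with $b_2^+=1$ \cite{d86,d87} fails for the Enriques surface, whose first homology is $\Z/2$.

We deduce Theorem \ref{thm:poincare} from a statement about embedded tori.

\begin{theorem}\label{thm:torus}
Let $W$ be a smooth, closed, connected, oriented 4-manifold with $b_2^+(W)=1$, and let $\Sigma\subset W$ be a smoothly embedded torus of self-intersection $1$. Write $-L$ for the orthogonal complement of $[\Sigma]$ in $L_W$. Then $L$ is isomorphic to $\langle 1\rangle^r$ or $E_8\oplus\langle 1\rangle^r$ for some $r\geqslant 0$.
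\end{theorem}

Both cases occur: take a line with a trivial handle added, or a cubic through eight of the blown-up points, in a blow-up of $\C\mathbb{P}^2$. Write $S^3_{-1}(K)$ for $-1$ surgery on a knot $K\subset S^3$.

\begin{corollary}\label{cor:surgery}
Let $Y$ be an integer homology 3-sphere that is rationally homology cobordant to $S^3_{-1}(K)$, where $K$ has slice genus at most $1$. Then $\mathscr{I}(Y)\subset\{0,E_8\}$.
\end{corollary}

To prove this, let $X$ be negative definite with boundary $Y$. Attach the rational homology cobordism, and then the trace of the surgery with its orientation reversed, as in \cite[Cor.~1]{fr-ineq}. The result is a closed manifold $W$ with $b_2^+(W)=1$. The core of the 2-handle and a genus one surface in the 4-ball form a torus of self-intersection $1$. Its orthogonal complement contains the unimodular lattice $L_X$ and has the same rank, so the two are equal, and Theorem \ref{thm:torus} applies. Taking $K$ to be the left-handed trefoil gives Theorem \ref{thm:poincare}.

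The proof of Theorem \ref{thm:torus} takes its plan from Scaduto's work on Niemeier lattices \cite{sc-niemeier}, which builds on \cite{fr-equiv,fr-ineq,sc-forms}. One chooses a vector $w\in L$ that is shortest in its class modulo $2L$, and a moduli space whose reducibles are indexed by the shortest vectors of that class. The embedded surface forces a signed count of these reducibles to vanish in a range of degrees. For instantons with rational coefficients the range is too small, and the idea of \cite{sc-forms,sc-niemeier} is to enlarge it by working modulo a power of 2. We keep the vector, the count and the surface, but enlarge the range by coupling the connection to a spinor. The resulting identity holds over $\Q$, where the order of the torsion can be cancelled.

The moduli space is the $SO(3)$ monopole cobordism of Pidstrigach and Tyurin \cite{pt}, and our identity is of the kind predicted by Mari\~no, Moore and Peradze \cite{mmp}. Feehan, Kronheimer, Leness and Mrowka \cite{fklm} derived such identities from the cobordism assuming a conjecture about reducibles at which bubbling occurs, and Feehan and Leness \cite{fl-scst} derived them assuming a gluing hypothesis. We assume neither. We choose a bundle adapted to $w$ and a metric adapted to the torus, for which no such reducibles exist. The theorems of \cite{fl2a,fl2b} on the remaining reducibles then suffice.

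\textbf{Outline.} Section \ref{sec:obstruction} states the obstruction and deduces Theorem \ref{thm:torus} from it. Section \ref{sec:monopoles} collects the facts we need about $SO(3)$ monopoles. The obstruction is proved in Section \ref{sec:sum}. Section \ref{sec:ends} contains further applications and a remaining question.

\section{The obstruction}\label{sec:obstruction}

Let $L$ be a positive definite unimodular lattice of rank $n$, with pairing $x\cdot y$ and norm $x^2=x\cdot x$. We follow the notation of \cite{sc-niemeier}. For $S\subset L$, let $\Min(S)$ be the set of shortest vectors in $S$, and call $w$ \emph{extremal} if $w\in\Min(w+2L)$. For extremal $w$, for $a\in L$ and for $m\geqslant 0$, Fr\o yshov's count is
\[
\eta(L,w,a,m)\;:=\;\frac12\sum_{z\in\Min(w+2L)}(-1)^{((z+w)/2)^2}(a\cdot z)^m,
\]
where $(a\cdot z)^0=1$. The characteristic vectors form a coset $\Char(L)$ of $2L$. The shortest ones have norm $n-8\delta(L)$, where $\delta(L)$ is a non-negative integer that vanishes only when $L$ is diagonal \cite{elkies1}. For $\xi\in\Min(\Char(L))$ put
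\[
S_i^\xi\;:=\;\{u\in L:\ u^2=i=-u\cdot\xi\}.
\]
Thus $\xi+2u$ is a shortest characteristic vector exactly when $u$ lies in some $S_i^\xi$.

Now let $W,\Sigma,L$ be as in Theorem \ref{thm:torus}. Surgery on loops that are disjoint from $\Sigma$ and form a basis of $H_1(W;\Z)/\mathrm{Tor}$ does not change $L$. We therefore assume from now on that $b_1(W)=0$. We first recall that
\begin{equation}\label{eq:delta}
\delta(L)\;\leqslant\;1.
\end{equation}
Indeed, by Behrens and Golla \cite[Thms.~1.1, 6.1]{bg}, a compact negative semidefinite 4-manifold $Z$ with boundary $T^3$ satisfies $c_1(\s)^2+b_2^-(Z)\leqslant 8$ for every spin$^c$ structure $\s$ that is torsion on the boundary. There is no condition on torsion in $H_1(Z;\Z)$. Blow up a point of $\Sigma$, and let $Z$ be the exterior of the resulting torus of self-intersection $0$. Then $b_2^-(Z)=n$, and the inequality reads $n-\xi^2\leqslant 8$ for every $\xi\in\Char(L)$.

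\begin{theorem}\label{thm:obstruction}
Let $W,\Sigma,L$ be as in Theorem \ref{thm:torus}, and suppose $\delta(L)=1$. Let $\xi$ be a shortest characteristic vector of $L$, and let $w\in S_j^\xi$ with $j\geqslant 2$. Then
\[
\eta(L,w,a,m)\;=\;0\qquad\text{for all $a\in L$ and all $0\leqslant m<w^2$.}
\]
\end{theorem}

For comparison, the rational instanton inequality of \cite{fr-ineq} gives $\eta=0$ for $m<w^2-4$. The mod 4 inequality of \cite{sc-forms} gives $\eta\equiv0\pmod 4$ for $m<w^2-2$ when there is no 2-torsion. These two results apply to every extremal $w$, while Theorem \ref{thm:obstruction} applies to the special ones described next.

\subsection{Extremal vectors from characteristic vectors}

\begin{lemma}\label{lem:lattice}
Let $L$ be positive definite and unimodular, let $\xi\in\Min(\Char(L))$, and let $w\in S_j^\xi$.
\begin{itemize}
\item[(i)] The vector $w$ is extremal, and $\xi+w+z\in\Min(\Char(L))$ for every $z\in\Min(w+2L)$.
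\item[(ii)] If $S_i^\xi$ is empty for $0<i<j$, then $\Min(w+2L)=\{w,-w\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $(\xi+w)^2=\xi^2-j$. If $z\in w+2L$, both vectors $\xi+w\pm z$ are characteristic, so
\[
2\xi^2\;\leqslant\;(\xi+w+z)^2+(\xi+w-z)^2\;=\;2\xi^2-2j+2z^2 .
\]
Hence $z^2\geqslant j=w^2$, and equality holds exactly when both vectors are shortest. This proves (i).

For (ii), let $z\in\Min(w+2L)$ and put $u_\pm=(w\pm z)/2$. By (i), $u_\pm\in S^\xi_{i_\pm}$ for some $i_\pm\geqslant0$, and $i_++i_-=(w^2+z^2)/2=j$. So one of $u_\pm$ is zero, and $z=\pm w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}

Write $L=L_0\oplus\langle1\rangle^r$ with $L_0$ reduced. If $\delta(L)=0$ then $L$ is diagonal, so by (\ref{eq:delta}) we may assume $\delta(L_0)=\delta(L)=1$. Let $\xi_0$ be a shortest characteristic vector of $L_0$. Then $\xi=\xi_0+(1,\ldots,1)$ is a shortest characteristic vector of $L$.

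Suppose $\xi_0\neq0$. Since $-\xi_0\in S_i^{\xi_0}$ for $i=\xi_0^2$, there is a least $j>0$ such that $S_j^{\xi_0}\subset L_0$ is nonempty. As $L_0$ is reduced, $j\geqslant2$. Choose $w\in S_j^{\xi_0}\subset S_j^\xi$. Lemma \ref{lem:lattice}(ii), applied in $L_0$, gives
\[
\Min(w+2L)\;=\;\Min(w+2L_0)\;=\;\{w,-w\}.
\]
Take $m\in\{0,1\}$ with $m\equiv j\pmod2$. Then $m<j$, and $\eta(L,w,w,m)=(-1)^jj^m\neq0$. This contradicts Theorem \ref{thm:obstruction}.

Therefore $\xi_0=0$. Then $L_0$ is even, of rank $8\delta(L_0)=8$, and so it is $E_8$.\qed

\section{$SO(3)$ monopoles}\label{sec:monopoles}

The results in this section are due to Feehan and Leness \cite{fl1,fl2a,fl2b}, with transversality due to Feehan \cite{feehan} and Teleman \cite{teleman}. They allow arbitrary torsion in homology.

Let $M$ be a smooth, closed, connected, oriented 4-manifold with $b_1=0$ and $b_2^+=3$, and fix a homology orientation. We write $Q(x,y)$ for the intersection form and put $Q(x)=Q(x,x)$. Degree 2 cohomology classes are identified with their Poincar\'e duals.

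Fix a spin$^c$ structure $\s_0$, with spinor bundles $\mathbb{S}^\pm$, and a Hermitian bundle $\E$ of rank 2. Put
\begin{gather*}
\lambda\;=\;c_1(\s_0)+c_1(\E),\qquad p\;=\;Q(c_1(\E))-4c_2(\E),\\
d_a\;=\;-2p-12,\qquad n_a\;=\;\tfrac14\left(p+Q(\lambda)-\sigma(M)\right).
\end{gather*}
Here $d_a$ is the expected dimension of the instanton moduli space for $\E$, and $n_a$ is the complex index of the Dirac operator coupled to $\E$. Fix a unitary connection on the line bundle $\det\mathbb{S}^+\otimes\det\E$, with curvature $F_\lambda$.

An \emph{$SO(3)$ monopole} consists of a connection $A$ on $\E$ with fixed determinant and a section $\Phi$ of $\mathbb{S}^+\otimes\E$, satisfying
\[
(F_A^+)_0\;=\;\tau(\Phi\otimes\Phi^*)_{00},\qquad D_A\Phi+\vartheta\cdot\Phi\;=\;0 .
\]
The subscripts denote trace-free parts. The \emph{parameters} are the metric with its Clifford multiplication, an automorphism $\tau$ of $\Lambda^+$ close to the identity, and a small complex 1-form $\vartheta$. For $\ell\geqslant0$, let $\mathscr{M}_\ell$ be the space of solutions on the bundle obtained from $\E$ by lowering $c_2$ by $\ell$. We divide both by gauge transformations of determinant one and by the circle that acts on $\Phi$ by scalars.

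For a spin$^c$ structure $\s$, let $\mathscr{R}(\s)$ be the moduli space of solutions to the perturbed Seiberg--Witten equations
\begin{equation}\label{eq:sw}
F_B^+-F_\lambda^+\;=\;\tau(\Psi\otimes\Psi^*)_0,\qquad D_B\Psi+\vartheta\cdot\Psi\;=\;0,
\end{equation}
where $F_B$ is the curvature of the determinant line of $\s$.

Assume that $c_1(\E)$ is odd on some embedded 2-sphere. This excludes projectively flat connections for every $\ell$. Then the following statements hold for generic parameters, and in particular for a dense set of parameters.

\begin{itemize}
\item[(a)] Each $\mathscr{R}(\s)$ contains no solution with $\Psi=0$, and is a compact regular moduli space of dimension $\frac14(Q(c_1(\s))-2\chi(M)-3\sigma(M))$. It computes the Seiberg--Witten invariant $\SW_M(\s)$.

\item[(b)] Each $\mathscr{M}_\ell$ is the disjoint union of three parts. The solutions with $\Phi=0$ form a manifold of irreducible instantons, of dimension $d_a-8\ell$. The reducible solutions form the disjoint union of the spaces $\mathscr{R}(\s)$ over all $\s$ with $Q(c_1(\s)-\lambda)=p+4\ell$. The rest is an orientable manifold $\mathscr{M}^*_\ell$ of dimension $d_a+2n_a-1-6\ell$.

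\item[(c)] Every sequence in $\mathscr{M}_0$ has a subsequence converging in the sense of Uhlenbeck to a point of $\mathscr{M}_\ell\times\mathrm{Sym}^\ell(M)$, for some $\ell\geqslant0$.

\item[(d)] Put $2D=d_a+2n_a-2$, and suppose $D\geqslant0$. If $\mathscr{R}(\s)\subset\mathscr{M}_0$ is zero-dimensional, then each of its points has a link in $\mathscr{M}_0^*$ homologous to $\pm\C\mathbb{P}^D$. Orient the links as boundaries, using a suitable fixed orientation of $\mathscr{M}_0^*$. For $h\in H_2(M;\Z)$, the $D$-th power of Donaldson's class $\mu(h)$ evaluates on their union to
\[
\pm\,2^{-D}\,(-1)^{Q(c_1(\s)-c_1(\s_0))/4}\;\SW_M(\s)\;Q(c_1(\s)-\lambda,h)^D ,
\]
where the first sign is independent of $\s$.
\end{itemize}

For (a)--(c) see \cite[\S\S 2--3]{fl2a}, and for (d) see \cite[\S\S 2--4]{fl2b}, in particular Theorem 4.13 there. The next statement is a case of \cite[Thm.~3.33]{fl2b}. We recall the dimension count, since it shows that no gluing theory is involved.

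\begin{theorem}[Feehan--Leness]\label{thm:fl}
Suppose that $n_a=2$ and $d_a\geqslant0$, so that $D=d_a/2+1$. Suppose that, for some generic parameters, every nonempty $\mathscr{R}(\s)$ is zero-dimensional and satisfies $Q(c_1(\s)-\lambda)\leqslant p$. Then for every $h\in H_2(M;\Z)$,
\[
\sum_{\s:\;Q(c_1(\s)-\lambda)=p}(-1)^{Q(c_1(\s)-c_1(\s_0))/4}\;\SW_M(\s)\;Q(c_1(\s)-\lambda,h)^D\;=\;0 .
\]
\end{theorem}

\begin{proof}
Represent $h$ by $D$ surfaces in general position, and choose generic codimension 2 representatives of $\mu(h)$ supported near them, as in \cite[\S 3]{fl2b}. They cut out an oriented 1-manifold in $\mathscr{M}_0^*$, which has dimension $2D+1$.

Consider an Uhlenbeck limit of points of this 1-manifold, with $\ell$ bubbles. Each bubble affects at most two of the surfaces, so the limiting solution lies on at least $D-2\ell$ of the representatives. It is not an instanton, because
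\[
d_a-8\ell-2(D-2\ell)\;=\;-2-4\ell\;<\;0 .
\]
If $\ell\geqslant1$, it does not lie in $\mathscr{M}_\ell^*$, because $2D+1-6\ell-2(D-2\ell)=1-2\ell<0$. Nor is it reducible when $\ell\geqslant1$, by (b) and the hypothesis. So all ends of the 1-manifold approach reducibles in $\mathscr{M}_0$. Their signed count is zero, and (d) evaluates it.
\end{proof}

\section{A fiber sum}\label{sec:sum}

In this section we prove Theorem \ref{thm:obstruction}. Throughout, $W,\Sigma,L$ are as in that theorem, with $b_1(W)=0$, and $n$ is the rank of $L$. The shortest characteristic vectors of $L$ have norm $n-8$.

\subsection{The manifold and its lattice}

Let $V$ be the blow-up of $W$ at a point of $\Sigma$, with exceptional sphere $e$. The proper transform $F\subset V$ of $\Sigma$ is a torus of self-intersection $0$ that meets $e$ once. Let $E(1)$ be the rational elliptic surface. It contains a smooth fiber $F'$, a section, and an $E_8$ plumbing of spheres disjoint from $F'$. Form the fiber sum
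\[
M\;=\;Z\cup_{T^3}Z',\qquad Z=V\setminus\nu(F),\qquad Z'=E(1)\setminus\nu(F').
\]
We choose the gluing so that the punctured sphere $e$ and the punctured section join to form a sphere $S\subset M$.

The meridians of $F$ and $F'$ bound these punctured spheres, so $b_1(Z)=b_1(Z')=0$ and $b_1(M)=0$. Additivity gives $\chi(M)=n+16$ and $\sigma(M)=-n-8$. Hence
\begin{equation}\label{eq:numbers}
b_2^+(M)=3,\qquad b_2(M)=n+14,\qquad 2\chi(M)+3\sigma(M)=8-n .
\end{equation}

Represent a basis of $L$ by surfaces in $W$ disjoint from $\Sigma$, and regard them as surfaces in $Z$. Together with the plumbing in $Z'$, they give an orthogonal splitting
\[
L_M\;=\;(-L)\oplus(-E_8)\oplus N ,
\]
with $N$ unimodular of rank 6. The \emph{$L$-component} of a spin$^c$ structure on $M$ or on $V$ means the component of its first Chern class in $L$. It is a characteristic vector.

Let $N_0$ be the image of $H_2(T^3;\Q)$ in $L_M\otimes\Q$. It is isotropic and lies in $N\otimes\Q$. It is dual to the image of the Mayer--Vietoris map $H^1(T^3;\Q)\to H^2(M;\Q)$, which is injective because $b_1(Z)=b_1(Z')=0$. So $N_0$ has dimension 3, and it is its own orthogonal complement in $N\otimes\Q$. Consequently, if $c_1(\s)$ vanishes on $T^3$, then modulo torsion
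\begin{equation}\label{eq:shape}
c_1(\s)=\zeta+\kappa+\nu,\qquad \zeta\in\Char(L),\quad\kappa\in2E_8,\quad\nu\in N_0,
\end{equation}
and $Q(c_1(\s))=-\zeta^2-\kappa^2$.

\subsection{Seiberg--Witten invariants}

The next computation is the familiar one for a fiber sum with $b_2^+=1$; compare \cite[\S 5]{fs}. It is the only place where the order of the torsion appears.

\begin{lemma}\label{lem:sw}
There is a sign $\epsilon$ with the following property. For every $\zeta\in\Min(\Char(L))$, the sum of $\SW_M(\s)$ over all $\s$ with $L$-component $\zeta$ equals $\epsilon\,|H_1(W;\Z)|$.
\end{lemma}

\begin{proof}
Fix a metric on $V$ and a self-dual harmonic form $\omega$ with $Q(\omega,F)>0$. A spin$^c$ structure $\s$ on $V$ has two invariants $\SW_V^\pm(\s)$, one for each chamber. We label them so that the unperturbed equations compute $\SW_V^+(\s)$ when $Q(c_1(\s),\omega)<0$, and $\SW_V^-(\s)$ when $Q(c_1(\s),\omega)>0$.

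Consider the spin$^c$ structures on $V$ with $L$-component $\zeta$ and $Q(c_1(\s),F)=0$. Modulo torsion, their first Chern classes are $\zeta+kF$ with $k=Q(c_1(\s),e)$ odd. For each odd $k$ there are $|H_1(W;\Z)|$ of them. Their moduli spaces have expected dimension zero, because $-\zeta^2=8-n=2\chi(V)+3\sigma(V)$. Let $b_k$ be the sum of their invariants $\SW_V^+$.

Only finitely many of these structures admit solutions to the unperturbed equations. So $b_k=0$ for $k\ll0$, and $\SW_V^-$ vanishes on them for $k\gg0$. In dimension zero, the wall-crossing formula \cite{km-thom,liliu} says that $\SW_V^+(\s)-\SW_V^-(\s)=\epsilon'$, for a sign $\epsilon'$ independent of $\s$. Hence $b_k=\epsilon'|H_1(W;\Z)|$ for $k\gg0$.

We now use the product formula along $T^3$ \cite{mms}, in the form proved by Taubes \cite{taubes}, which allows $b_2^+=1$ and arbitrary $H_1$. It expresses the invariants of $M$, and those invariants of $V$ whose Chern classes vanish on $F$, as products of relative invariants. The factor coming from $Z$ is common to both. The factor coming from $Z'$ is $\pm1$, and the one from $\nu(F)$ is $\pm(t+t^3+\cdots)$, where $t$ is dual to $F$. Collect the terms with $L$-component $\zeta$, and record only the pairing of $c_1$ with $S$ or $e$. This gives
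\[
\sum_{\s}\SW_M(\s)\,t^{Q(c_1(\s),S)}\;=\;\pm\,(t-t^{-1})\sum_{k\text{ odd}}b_k\,t^k ,
\]
where the left sum is over the $\s$ with $L$-component $\zeta$, and the sign is independent of $\zeta$. The choice of chamber on $V$ is immaterial, since $t-t^{-1}$ annihilates $\sum_{k\text{ odd}}t^k$. Both sides are Laurent polynomials. At $t=1$ the right side telescopes to $\pm\sum_k(b_k-b_{k+2})=\mp\epsilon'|H_1(W;\Z)|$.
\end{proof}

\subsection{The bundle and the metric}

Fix $\xi$ and $w\in S_j^\xi$ as in Theorem \ref{thm:obstruction}, and a vector $v\in E_8$ of norm 4. Let $\lambda\in H^2(M;\Z)$ be dual to a surface, disjoint from $T^3$, that represents
\[
(\xi+w)+v\;\in\;(-L)\oplus(-E_8).
\]
By Lemma \ref{lem:sw} there is a spin$^c$ structure $\s_0$ with $L$-component $\xi$ and $\SW_M(\s_0)\neq0$. Let $\E$ be the direct sum of a trivial line bundle and the line bundle with first Chern class $\lambda-c_1(\s_0)$. Then $\lambda$ agrees with the class of the same name in Section \ref{sec:monopoles}.

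Since $v\notin2E_8$, the class $\lambda$ is odd on one of the spheres of the $E_8$ plumbing. The class $c_1(\s_0)$ is even on each of them. So $c_1(\E)$ is odd on an embedded sphere, and (a)--(d) apply.

Theorem \ref{thm:fl} requires certain moduli spaces to be empty, which is stronger than the vanishing of their invariants. We arrange this by stretching a flat neck, in the spirit of \cite{km-thom}.

\begin{lemma}\label{lem:neck}
There are generic parameters with the following property. If $\mathscr{R}(\s)$ is nonempty, then it is zero-dimensional, and modulo torsion $c_1(\s)=\zeta+\nu$ with $\zeta\in\Min(\Char(L))$ and $\nu\in N_0$.
\end{lemma}

\begin{proof}
Let $g_T$ be a metric on $M$ that contains a flat neck $[0,T]\times\R^3/\Z^3$ between $Z$ and $Z'$, and is independent of $T$ elsewhere. The line bundle with class $\lambda$ is trivial on the neck. Choose its connection to be flat there, and independent of $T$ elsewhere. Below, $C_1,C_2,\ldots$ are constants independent of $T$ and $\s$.

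First take $\tau=1$ and $\vartheta=0$, and let $(B,\Psi)$ solve (\ref{eq:sw}). If $s$ is the scalar curvature, the Weitzenb\"ock formula gives
\[
\int_M|\Psi|^4\;\leqslant\;C_1\int_M\left(|s|+|F_\lambda^+|\right)|\Psi|^2 .
\]
Both $s$ and $F_\lambda$ vanish on the neck, so $\|\Psi\|_{L^4}\leqslant C_2$. The first equation in (\ref{eq:sw}) then gives $\|F_B^+\|_{L^2}\leqslant C_3$. If $Q(c_1(\s))\geqslant8-n$, the Chern--Weil formula yields
\begin{equation}\label{eq:upper}
\|F_B\|^2_{L^2}\;=\;2\|F_B^+\|_{L^2}^2-4\pi^2Q(c_1(\s))\;\leqslant\;C_4 .
\end{equation}
On the other hand, suppose $c_1(\s)$ is nonzero on $T^3$. Then it is nonzero on a coordinate 2-torus, and the integral of $|F_B|^2$ over each parallel copy of that torus is at least $4\pi^2$. So
\begin{equation}\label{eq:lower}
\|F_B\|_{L^2}^2\;\geqslant\;4\pi^2T .
\end{equation}

Fix $T$ with $4\pi^2T>4C_4$. With $T$ fixed, (\ref{eq:upper}) and (\ref{eq:lower}) persist up to a factor of 2, uniformly in $\s$, for all parameters that are sufficiently $C^2$-close to the ones just used. Indeed, the Weitzenb\"ock inequality changes only by small multiples of $\int|\Psi|^2$ and $\int|\Psi|^4$. Choose generic parameters in this neighborhood.

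Now let $\mathscr{R}(\s)$ be nonempty. By (a) and (\ref{eq:numbers}), $Q(c_1(\s))\geqslant8-n$. The two estimates are then incompatible unless $c_1(\s)$ vanishes on $T^3$. So $c_1(\s)$ has the form (\ref{eq:shape}), with $\zeta^2+\kappa^2\leqslant n-8$. Every characteristic vector of $L$ has norm at least $n-8$. Hence $\zeta^2=n-8$ and $\kappa=0$, and $\mathscr{R}(\s)$ has dimension zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstruction}}

Use the parameters of Lemma \ref{lem:neck}. Since $\SW_M(\s_0)\neq0$, that lemma gives $c_1(\s_0)=\xi+\nu_0$ with $\nu_0\in N_0$. So $c_1(\E)=w+v-\nu_0$ modulo torsion, and $c_2(\E)=0$. Using $(\xi+w)^2=n-8-j$, we find
\[
p=-j-4,\qquad Q(\lambda)=-n+j+4 .
\]
Together with $\sigma(M)=-n-8$, this gives
\[
d_a=2j-4\geqslant0,\qquad n_a=2,\qquad D=j-1 .
\]

Suppose $\mathscr{R}(\s)$ is nonempty, and write $c_1(\s)=\zeta+\nu$ as in Lemma \ref{lem:neck}. Put $z=\zeta-\xi-w$, which lies in $w+2L$. Then $c_1(\s)-\lambda=z-v+\nu$. The vector $w$ is extremal by Lemma \ref{lem:lattice}(i), so
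\[
Q(c_1(\s)-\lambda)\;=\;-z^2-4\;\leqslant\;-j-4\;=\;p ,
\]
with equality exactly when $z\in\Min(w+2L)$. Thus the hypotheses of Theorem \ref{thm:fl} hold, and the structures that contribute to its sum are sorted by the elements $z$ of $\Min(w+2L)$.

For the structures belonging to a given $z$, we have $c_1(\s)-c_1(\s_0)=(z+w)+(\nu-\nu_0)$ with $\nu-\nu_0\in N_0$. They therefore all carry the same sign $(-1)^{((z+w)/2)^2}$. Their $L$-component $\xi+w+z$ is a shortest characteristic vector by Lemma \ref{lem:lattice}(i). By Lemma \ref{lem:sw}, their invariants add up to $\epsilon|H_1(W;\Z)|$.

Take $h=a+b$ with $a\in L$ and $b\in E_8$. Then $Q(c_1(\s)-\lambda,h)=b\cdot v-a\cdot z$, and Theorem \ref{thm:fl} becomes
\[
|H_1(W;\Z)|\sum_{z\in\Min(w+2L)}(-1)^{((z+w)/2)^2}\,(a\cdot z-b\cdot v)^{j-1}\;=\;0 .
\]
This is an equality of integers, so we may cancel the first factor. As $b$ varies, $b\cdot v$ takes infinitely many values. Hence the polynomial
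\[
\sum_{m=0}^{j-1}\binom{j-1}{m}\,\eta(L,w,a,m)\,x^{j-1-m}
\]
in $x$ vanishes identically, and $\eta(L,w,a,m)=0$ for $0\leqslant m\leqslant j-1$.\qed

\begin{remark}
The range of degrees cannot be enlarged. Take $L=E_8\oplus\langle1\rangle^j$, let $w$ be the sum of the $j$ standard basis vectors of the diagonal summand, and let $\xi=-w$. Then $\eta(L,w,a,m)$ vanishes for $m<j$, but $\eta(L,w,w,j)=\pm2^{j-1}j!$.
\end{remark}

\section{Loose ends}\label{sec:ends}

\subsection{Brieskorn spheres}

For $k\geqslant1$, the Brieskorn sphere $\Sigma(2,3,6k-1)$ is $-1$ surgery on a twist knot of genus one. It bounds the trace of this surgery. It also bounds its canonical plumbing, which contains the $E_8$ graph. Corollary \ref{cor:surgery} therefore gives
\[
\mathscr{I}(\Sigma(2,3,6k-1))\;=\;\{0,E_8\}\qquad\text{for all }k\geqslant1 .
\]

The sphere $\Sigma(2,5,9)$ bounds $-\Gamma_{12}$, where $\Gamma_{12}$ is the reduced unimodular lattice of rank 12; see \cite{sc-forms}. So $\Sigma(2,5,9)$ is not rationally homology cobordant to $S^3_{-1}(K)$ for any knot $K$ of slice genus at most 1. The correction term does not detect this, since $\Sigma(2,5,9)$ and $P$ both have $d=2$.

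\subsection{The links of $E_6$ and $E_7$}

For $q\in\{2,3\}$, let $Y_q$ be the boundary of the negative definite $E_{9-q}$ plumbing. It is $-q$ surgery on the left-handed trefoil. Golla and Scaduto \cite{gs} studied fillings of such surgeries without 2-torsion. Theorem \ref{thm:poincare} determines the lattices of all their negative definite fillings.

\begin{prop}
$\mathscr{I}(Y_2)=\{\langle2\rangle,E_7\}$ and $\mathscr{I}(Y_3)=\{\langle3\rangle,E_6\}$.
\end{prop}

\begin{proof}
The listed lattices are realized by the trace of the surgery and by the plumbing. Conversely, let $X$ be negative definite with boundary $Y_q$, and put $L=-L_X$. The complement of the $E_{9-q}$ plumbing in the $E_8$ plumbing is a cobordism from $Y_q$ to $P$ with lattice $-A_{q-1}$. Attach it to $X$. By Theorem \ref{thm:poincare}, $L\oplus A_{q-1}$ has finite index in $\langle1\rangle^r$ or in $E_8\oplus\langle1\rangle^r$.

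The sublattice $A_{q-1}$ is primitive, because its determinant $q$ is squarefree. So its orthogonal complement has determinant $q$. As $\det L$ divides $|H_1(Y_q;\Z)|=q$ \cite[\S 2.2]{cp}, the lattice $L$ equals this complement. The roots of $A_{q-1}$ lie either all in $E_8$ or all in $\langle1\rangle^r$. Hence the reduced part of $L$ is $E_{9-q}$, $\langle q\rangle$ or $E_8\oplus\langle q\rangle$.

In the last case, the inequality $c_1(\s)^2+b_2(X)\leqslant4d(Y_q,\s|_{Y_q})$ of \cite[Thm.~9.6]{os} would give $Y_q$ a correction term of at least 2. But the largest correction term of $Y_q$ is $(9-q)/4$, by the plumbing formula of \cite{os-plumbed}.
\end{proof}

\subsection{Higher genus}

The geometric 4-genus of a lattice in \cite{sc-niemeier} is defined using 4-manifolds without 2-torsion. Theorem \ref{thm:torus} shows that $E_8$ remains the only nonzero reduced lattice of genus at most one when that restriction is dropped. Our argument stops there. It uses the flat metric on $T^3$, and Theorem \ref{thm:obstruction} says nothing about even lattices, for which $\xi=0$. In particular, we do not know whether the genus two classification of \cite{sc-forms}, or the distinction between $D_{24}$ and $A_{24}$ in \cite{sc-niemeier}, survives in the presence of 2-torsion.

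\begin{thebibliography}{FKLM99}
\small

\bibitem[BG18]{bg} S.~Behrens and M.~Golla, Heegaard Floer correction terms, with a twist, \emph{Quantum Topol.} 9 (2018).

\bibitem[CP18]{cp} D.~H.~Choe and K.~Park, On intersection forms of definite 4-manifolds bounded by a rational homology 3-sphere, \emph{Topology Appl.} 238 (2018); arXiv:1704.04419.

\bibitem[Don83]{d83} S.~K.~Donaldson, An application of gauge theory to four-dimensional topology, \emph{J. Differential Geom.} 18 (1983).

\bibitem[Don86]{d86} S.~K.~Donaldson, Connections, cohomology and the intersection forms of 4-manifolds, \emph{J. Differential Geom.} 24 (1986).

\bibitem[Don87]{d87} S.~K.~Donaldson, The orientation of Yang--Mills moduli spaces and 4-manifold topology, \emph{J. Differential Geom.} 26 (1987).

\bibitem[Elk95a]{elkies1} N.~D.~Elkies, A characterization of the $\Z^n$ lattice, \emph{Math. Res. Lett.} 2 (1995).

\bibitem[Elk95b]{elkies2} N.~D.~Elkies, Lattices and codes with long shadows, \emph{Math. Res. Lett.} 2 (1995).

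\bibitem[Fee00]{feehan} P.~M.~N.~Feehan, Generic metrics, irreducible rank-one PU(2) monopoles, and transversality, \emph{Comm. Anal. Geom.} 8 (2000).

\bibitem[FKLM99]{fklm} P.~M.~N.~Feehan, P.~B.~Kronheimer, T.~G.~Leness and T.~S.~Mrowka, PU(2) monopoles and a conjecture of Mari\~no, Moore, and Peradze, \emph{Math. Res. Lett.} 6 (1999).

\bibitem[FL98]{fl1} P.~M.~N.~Feehan and T.~G.~Leness, PU(2) monopoles. I. Regularity, Uhlenbeck compactness, and transversality, \emph{J. Differential Geom.} 49 (1998).

\bibitem[FL01a]{fl2a} P.~M.~N.~Feehan and T.~G.~Leness, PU(2) monopoles and links of top-level Seiberg--Witten moduli spaces, \emph{J. Reine Angew. Math.} 538 (2001), 57--133.

\bibitem[FL01b]{fl2b} P.~M.~N.~Feehan and T.~G.~Leness, PU(2) monopoles. II. Top-level Seiberg--Witten moduli spaces and Witten's conjecture in low degrees, \emph{J. Reine Angew. Math.} 538 (2001), 135--212.

\bibitem[FL19]{fl-scst} P.~M.~N.~Feehan and T.~G.~Leness, The SO(3) monopole cobordism and superconformal simple type, \emph{Adv. Math.} 356 (2019).

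\bibitem[FS98]{fs} R.~Fintushel and R.~J.~Stern, Knots, links, and 4-manifolds, \emph{Invent. Math.} 134 (1998).

\bibitem[Fr95]{fr-thesis} K.~A.~Fr\o yshov, \emph{On Floer homology and 4-manifolds with boundary}, D.Phil. thesis, Oxford, 1995.

\bibitem[Fr02]{fr-equiv} K.~A.~Fr\o yshov, Equivariant aspects of Yang--Mills Floer theory, \emph{Topology} 41 (2002).

\bibitem[Fr04]{fr-ineq} K.~A.~Fr\o yshov, An inequality for the $h$-invariant in instanton Floer theory, \emph{Topology} 43 (2004).

\bibitem[GS19]{gs} M.~Golla and C.~Scaduto, On definite lattices bounded by integer surgeries along knots with slice genus at most 2, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem[KM94]{km-thom} P.~B.~Kronheimer and T.~S.~Mrowka, The genus of embedded surfaces in the projective plane, \emph{Math. Res. Lett.} 1 (1994).

\bibitem[LL95]{liliu} T.-J.~Li and A.~Liu, General wall crossing formula, \emph{Math. Res. Lett.} 2 (1995).

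\bibitem[MMP99]{mmp} M.~Mari\~no, G.~Moore and G.~Peradze, Superconformal invariance and the geography of four-manifolds, \emph{Comm. Math. Phys.} 205 (1999).

\bibitem[MMS97]{mms} J.~W.~Morgan, T.~S.~Mrowka and Z.~Szab\'o, Product formulas along $T^3$ for Seiberg--Witten invariants, \emph{Math. Res. Lett.} 4 (1997).

\bibitem[OS03a]{os} P.~Ozsv\'ath and Z.~Szab\'o, Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary, \emph{Adv. Math.} 173 (2003).

\bibitem[OS03b]{os-plumbed} P.~Ozsv\'ath and Z.~Szab\'o, On the Floer homology of plumbed three-manifolds, \emph{Geom. Topol.} 7 (2003).

\bibitem[PT95]{pt} V.~Pidstrigach and A.~Tyurin, Localisation of the Donaldson's invariants along Seiberg--Witten classes, arXiv:dg-ga/9507004.

\bibitem[Sca18a]{sc-forms} C.~Scaduto, On definite lattices bounded by a homology 3-sphere and Yang--Mills instanton Floer theory, arXiv:1805.07875.

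\bibitem[Sca18b]{sc-niemeier} C.~Scaduto, Niemeier lattices, smooth 4-manifolds and instantons, arXiv:1808.10321.

\bibitem[Tau01]{taubes} C.~H.~Taubes, The Seiberg--Witten invariants and 4-manifolds with essential tori, \emph{Geom. Topol.} 5 (2001).

\bibitem[Tel00]{teleman} A.~Teleman, Moduli spaces of PU(2)-monopoles, \emph{Asian J. Math.} 4 (2000).

\end{thebibliography}

\end{document}
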